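\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ent}{\mathsf{H}}
\DeclareMathOperator{\len}{len}
\let\leq\leqslant
\let\geq\geqslant
\let\epsilon\varepsilon
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep}

\begin{document}
\title{On adjacency labels for graphs with bounded tree-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph is \emph{induced-universal} for a family of graphs if it contains every member of the family as an induced subgraph.
Its vertices can serve as labels from which adjacency is read off.

We show that the $n$-vertex graphs of tree-width at most $k$ have an induced-universal graph with $2^{O(k^2)}n$ vertices, or equivalently, adjacency labels of $\log n+O(k^2)$ bits.
For every fixed $k$ this is optimal up to an additive constant.
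It removes the dependence on $n$ from the term $O(k\log\log(n/k))$ of Gavoille and Labourel, and extends the theorem of Alstrup, Dahlgaard, and Knudsen from forests to all classes of bounded tree-width.

We also show that the term $O(k^2)$ cannot be replaced by $o(k\log k)$.
\end{abstract}

\maketitle

\section{Introduction}
An \emph{adjacency labeling scheme} for a family of graphs assigns distinct bit strings to the vertices of each member, so that the two strings alone tell whether two vertices are adjacent.
A graph $U$ is \emph{induced-universal} for the family if every member is isomorphic to an induced subgraph of $U$.
Labels of $\ell$ bits exist exactly when there is an induced-universal graph with at most $2^\ell$ vertices.

This correspondence was observed by Kannan, Naor, and Rudich~\cite{KNR}, who began the systematic study of such schemes, as did Muller~\cite{Muller}.
For graphs on $n$ vertices the best one can hope for is an induced-universal graph with $O(n)$ vertices, that is, labels of $\log n+O(1)$ bits.
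(All logarithms are binary.)

Even for forests it took a long time to get there.
The bound $O(n^2)$ of~\cite{KNR} was lowered to $O(n\log n)$ by Chung~\cite{Chung}, to $n2^{O(\log^*n)}$ by Alstrup and Rauhe~\cite{AR}, and finally to $O(n)$ by Alstrup, Dahlgaard, and Knudsen~\cite{ADK}.
For planar graphs, Dujmovi\'c et al.~\cite{DEGJMM} obtained $n^{1+o(1)}$, improving on Bonamy, Gavoille, and Pilipczuk~\cite{BGP}; see also~\cite{GJ}.
These results on planar graphs build on labels for graphs of bounded tree-width, which are our subject.

\subsection{Adjacency labels and tree-width}
Let $u(n,k)$ be the least number of vertices of an induced-universal graph for the $n$-vertex graphs of tree-width at most $k$.
Gavoille and Labourel~\cite{GL} found labels of $\log n+O(k\log\log(n/k))$ bits, so that $u(n,k)\leq n(\log n)^{O(k)}$.
For $k=1$ the polylogarithmic factor is removed in~\cite{ADK}.
Linear bounds are also known for some classes of bounded degree, such as outerplanar graphs of bounded degree~\cite{Chung,AdR}.

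To the best of our knowledge, the bound of~\cite{GL} has not been improved for any fixed $k\geq2$, and it has remained open whether a linear bound holds, even for outerplanar graphs.
We prove that it holds for every $k$.

\begin{theorem}\label{thm:upper}
For all $k,n\geq1$ we have
\[
 u(n,k)\leq 2^{O(k^2)}\,n,
\]
where the implied constant is absolute.
\end{theorem}

In particular, labels of $\log n+O(1)$ bits exist for outerplanar graphs, series-parallel graphs, and planar $3$-trees.
By the grid theorem~\cite{RS}, the same is true for every minor-closed class that excludes a planar graph.

\subsection{Lower bounds on the label length}
A graph of tree-width $k$ has fewer than $kn$ edges, and one might expect that $\log n+O(k)$ bits always suffice.
This is not so.

\begin{theorem}\label{thm:lower}
For every $k\geq8$ there is an $n=2^{O(\sqrt k\log k)}$ such that
\[
 u(n,k)\geq k^{(1/8-o(1))k}\,n,
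\]
where $o(1)$ refers to $k\to\infty$.
\end{theorem}

Thus $\sup_n u(n,k)/n$ lies between $2^{\Omega(k\log k)}$ and $2^{O(k^2)}$.
For the value of $n$ in Theorem~\ref{thm:lower}, the labels of Gavoille and Labourel have optimal length up to a constant factor.

\subsection{Proof ideas and organization}
Our starting point is Wiechert's proof~\cite{Wiechert} that $k$-trees have queue-number at most $2^k-1$.
There the graph is cut into parts, each attached to a clique.
The parts are sorted by the last vertex $c$ of their clique, and an edge to another vertex $v$ of the clique is handled through the edge $vc$, which induction has already dealt with.
We use this principle to assign addresses.
A part is filed under the last vertex of its clique, that vertex is filed under the last of the remaining ones, and so on.
The number of places where a vertex is filed is then bounded in terms of $k$, and each vertex can recognize all parts attached to it from their addresses.

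As in~\cite{AR}, we delete a small set of \emph{hubs} and treat the remaining pieces recursively, in roughly $\log^*n$ rounds.
Hubs are rare, so they can afford to store extra information.
The other vertices cannot spend even one bit per round, for instance to say that they are adjacent to a hub.
We therefore sort the pieces by a coarse description of their embedding, which we call a \emph{pattern}, and let the hubs store how much room each pattern takes.
The $i$-th round then costs only a factor $1+O(2^{-i})$.

Rounding intervals with a summable loss is an idea from~\cite{ADK}.
We also use concentrators~\cite{Pinsker}, which Capalbo~\cite{Capalbo} applied to universal graphs.
The graphs for Theorem~\ref{thm:lower} arise by repeatedly stacking vertices on cliques, as in the lower bound of~\cite{Wiechert}, but with random choices in place of a game.

Section~\ref{sec:prel} contains the definitions and two lemmas on tree-width.
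Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper} and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.
Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prel}
We write $[N]=\{1,\ldots,N\}$, and all intervals are intervals of integers.
For a set $V'$ of vertices, $N(V')$ is the set of vertices outside $V'$ with a neighbor in $V'$.
We fix $k\geq1$ and put
\[
 b=2k+2.
\]
All constants hidden in $O(\cdot)$ are absolute.

We say that an object is \emph{determined by $x$ and $t$ extra bits} if it is the value of a fixed function at $x$ and a suitable string of $t$ bits.
The function may depend on the numerical parameters at hand, but not on the graph or the set that is being encoded.

\subsection{Tree-width}
A \emph{tree-decomposition} of $G$ assigns to each vertex a non-empty subtree of a tree $T$, such that adjacent vertices get intersecting subtrees.
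The \emph{bag} $B_y$ of a node $y$ consists of the vertices whose subtrees contain $y$.
The \emph{tree-width} of $G$ is at most $k$ if there is a tree-decomposition whose bags have size at most $k+1$.

As in~\cite{Wiechert}, a \emph{$k$-tree} is a graph with a linear order on its vertices in which the earlier neighbors of each vertex form a clique of size at most $k$.
We call these neighbors its \emph{parents}.
If all bags of a tree-decomposition have size at most $k+1$, then turning each bag into a clique gives a $k$-tree.
Conversely, $k$-trees have tree-width at most $k$.

\subsection{Short labels}
The next lemma is essentially due to Gavoille and Labourel~\cite{GL}.
We include a proof of the form that we need.

\begin{lemma}\label{lem:names}
Let $H$ be a $(b-1)$-tree with at most $N$ vertices, and let $W=b(\lfloor\log N\rfloor+1)$.
The vertices of $H$ can be given distinct \emph{names} in $[NW]$ with the following property.
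For each clique $Q$ there is a $z\in[N]$ such that the name of every vertex of $Q$ is determined by $z$ and $O(\log W)$ extra bits.
\end{lemma}
\begin{proof}
Deleting a suitable bag of size at most $b$ leaves components with at most $N/2$ vertices.
Recursing on these, we obtain a tree-decomposition whose tree is a path with at most $N$ nodes and whose bags have size at most $W$.
So each vertex $x$ has an interval $I_x\subseteq[N]$.
Color the vertices with $W$ colors so that vertices with intersecting intervals get different colors.

Let $2^\nu$ be the largest power of two that divides an element $\mu$ of $I_x$.
Then $I_x$ contains no other multiple of $2^\nu$.
The name of $x$ is the pair consisting of $\mu$ and the color of $x$, viewed as an element of $[NW]$.
These names are distinct.

The intervals of a clique $Q$ have a common point $z$.
For $x\in Q$, the number $\mu$ arises by rounding $z$ up or down to a multiple of $2^\nu$.
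It therefore suffices to record $\nu$, the direction of rounding, and the color.
\end{proof}

Let $G$ be a spanning subgraph of $H$.
The \emph{short label} of a vertex $x$ consists of
\begin{itemize}
 \item the number $z$ for the clique formed by $x$ and its parents,
 \item the extra bits for the names of $x$ and its parents, and
 \item one bit per parent, telling whether that parent is adjacent to $x$ in $G$.
\end{itemize}
There are $N2^{O(b\log W)}$ possible short labels, and distinct vertices get distinct ones.
We say that a short label \emph{points to} another one if it lists the name of the latter as that of an adjacent parent.
Two vertices are adjacent in $G$ if and only if one of their short labels points to the other.

\subsection{Hubs and pieces}
We use the following standard way of cutting a tree-decomposition.

\begin{lemma}\label{lem:pieces}
Let $G$ have tree-width at most $k$, let $S$ be a set of at most $b$ vertices, let $n=|V(G)\setminus S|$, and let $m\geq1$.
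Then $V(G)\setminus S$ can be partitioned into a set $X$ of \emph{hubs} and \emph{pieces} $V_1,\ldots,V_K$ such that
\begin{enumerate}
 \item $K\leq4(n/m+b+1)$ and $|X|\leq b(n/m+b+1)$,
 \item $|V_j|\leq m$, $|N(V_j)|\leq b$, and $N(V_j)\subseteq X\cup S$ for all $j$,
 \item there is a $(b-1)$-tree $H$ on $X$ that contains $G[X]$ and in which every set $N(V_j)\cap X$ is a clique.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a tree-decomposition with bags of size at most $k+1$ whose tree $T$ is rooted and has at most two children per node.
Charge each vertex outside $S$ to the top node of its subtree.
While the remaining tree has charge more than $m$, mark a deepest node whose remaining subtree has charge more than $m$, and remove that subtree.
This marks at most $n/m$ nodes.
Also mark the root and, for each $s\in S$, one node whose bag contains $s$.
Let $Y$ be the closure of the marked set under lowest common ancestors.
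Then $|Y|\leq2(n/m+b+1)$, and $T-Y$ has at most $2|Y|$ components, each of charge at most $m$.

Let $X=\bigcup_{y\in Y}B_y\setminus S$.
Each component of $T-Y$ defines a piece, consisting of the vertices whose subtrees lie inside it; empty pieces are dropped.
This gives (i) and the bound on $|V_j|$.

For $y\in Y$ let $y^+$ be its nearest proper ancestor in $Y$, with $y^+=y$ for the root.
Since $Y$ is closed under lowest common ancestors, the neighbors of any component of $T-Y$ lie in $\{y,y^+\}$ for some $y$.
Hence each $N(V_j)$ lies in some set $B_y\cup B_{y^+}$, which proves (ii).
For the same reason each edge of $G[X]$ lies in such a set.
The sets $(B_y\cup B_{y^+})\cap X$ are the bags of a tree-decomposition on the tree with node set $Y$ and edges $yy^+$.
Turning them into cliques gives (iii).
\end{proof}

\section{Upper bound -- Proof of Theorem~\ref{thm:upper}}\label{sec:upper}
We first show how to give addresses to cliques with almost no waste.
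Then we state and prove the induction step, and finally we deduce the theorem.

The first lemma is the usual random construction of a concentrator.

\begin{lemma}\label{lem:choices}
Let $R\geq4$ and $1\leq K\leq2R$ be integers, and let $0<\delta\leq1$.
Put $K'=\lfloor(1+\delta)K\rfloor$ and $D=\lceil\log(12R^2)/\delta\rceil$.
There are functions $f_1,\ldots,f_D\colon[R]\to[K']$ such that, for every $Z\subseteq[R]$ with $|Z|\leq K$, we can choose indices $i(x)$ that make the values $f_{i(x)}(x)$, $x\in Z$, distinct.
\end{lemma}
\begin{proof}
Choose all values independently and uniformly at random.
If the conclusion fails, then by Hall's theorem there is a set of $s\leq K$ elements whose values under all the functions lie in a set of size $s-1$.
We have $(s-1)/K'\leq1/(1+\delta)$, $K'\leq4R$, and $(1+\delta)^D\geq2^{\delta D}\geq12R^2$.
So the probability of failure is at most
\[
 \sum_{s\geq1}R^s(4R)^s(1+\delta)^{-Ds}\leq\sum_{s\geq1}3^{-s}<1.\qedhere
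\]
\end{proof}

We fix such functions once and for all for each choice of $R$, $K$, and $\delta$.
Next we allow the elements to have different sizes.

\begin{lemma}\label{lem:intervals}
Let $R\geq4$ and $0<\eta\leq1$.
Let the elements $x$ of a set $Z\subseteq[R]$ have positive integer weights $w(x)$ with sum $w(Z)\leq R$.
Then there are pairwise disjoint intervals $I(x)\subseteq[0,\lfloor(1+\eta)w(Z)\rfloor)$ with $|I(x)|\geq w(x)$, such that $I(x)$ is determined by $x$ and $O(\log(\eta^{-1}\log R))$ extra bits.
\end{lemma}
\begin{proof}
For $0<\gamma\leq1$, call the integers $\lfloor(1+\gamma)^j\rfloor$ with $j\geq0$ \emph{$\gamma$-round}.
Rounding a positive integer up to a $\gamma$-round one multiplies it by at most $1+\gamma$.
There are $O(\gamma^{-1}\log R)$ such integers up to $2R$.

Let $\delta=\eta/10$.
Round all weights up to $\delta$-round integers, and group the elements by their rounded weight.
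The number of groups is at most some $g=O(\delta^{-1}\log R)$ that depends only on $R$ and $\delta$.
Consider a group with rounded weight $w$, and round its cardinality up to a $\delta$-round integer $K$.
Reserve a block of $\lfloor(1+\delta)K\rfloor$ consecutive intervals of length $w$, and give distinct ones to the members of the group using Lemma~\ref{lem:choices}.
The blocks have total length at most $(1+\delta)^3w(Z)$.

Start the first block at $0$, and each further block at the first $(\delta/g)$-round integer that lies beyond the previous block.
The total space used is at most
\[
 (1+\delta/g)^g(1+\delta)^3w(Z)\leq e^{4\delta}w(Z)\leq(1+\eta)w(Z).
\]
To find $I(x)$ from $x$ we need $w$, $K$, the start of the block, and the index $i(x)$.
Each of these has $(\eta^{-1}\log R)^{O(1)}$ possible values.
\end{proof}

The following lemma is where we file cliques under their last vertices.

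\begin{lemma}\label{lem:cliques}
Let $R\geq4$ and $0<\epsilon\leq1$, and let $H$ be a $(b-1)$-tree whose vertices have distinct names in $[R]$.
Let $Q_1,\ldots,Q_K$ be cliques of $H$, not necessarily distinct, where $K\leq R/2$.
Suppose that they all have the same size $r\geq0$, and list each of them in the order of $H$.
Then there are distinct \emph{addresses} $a_1,\ldots,a_K\in[0,\lfloor(1+\epsilon)K\rfloor)$ and sets $J(x,h)\subseteq\Z$, for $x\in V(H)$ and $h\in[r]$, such that
\begin{enumerate}
 \item $a_j\in J(x,h)$ if and only if $x$ is the $h$-th vertex of $Q_j$,
 \item the sets $J(x,1),\ldots,J(x,r)$ are determined by the names of $x$ and its parents and $O(b2^b\log(b\epsilon^{-1}\log R))$ extra bits.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $K\geq1$.
Put $\eta=\epsilon/(2b)$, so that $(1+\eta)^r\leq e^{\epsilon/2}\leq1+\epsilon$.
A \emph{prefix} is an initial segment, possibly empty, of one of the lists $Q_j$.
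For a prefix $\sigma$ with $r$ vertices, let $\len(\sigma)$ be the number of $j$ with $Q_j=\sigma$.
For a shorter prefix let
\[
 \len(\sigma)=\Bigl\lfloor(1+\eta)\sum_x\len(\sigma x)\Bigr\rfloor,
\]
where the sum is over the vertices $x$ for which $\sigma x$ is a prefix.
By induction, $\len(\sigma)$ is at most $(1+\eta)^{r-|\sigma|}$ times the number of lists that begin with $\sigma$.
In particular, $\len(\sigma)\leq(1+\epsilon)K\leq R$.

We now give each prefix an interval $I(\sigma)$ of length at least $\len(\sigma)$, starting with $I(\emptyset)=[0,\len(\emptyset))$.
Given $I(\sigma)$, apply Lemma~\ref{lem:intervals} to the names of the vertices $x$ that extend $\sigma$, with weights $\len(\sigma x)$.
Shift the resulting intervals by the left end of $I(\sigma)$.
This gives pairwise disjoint intervals $I(\sigma x)\subseteq I(\sigma)$.
Finally, choose distinct addresses with $a_j\in I(Q_j)$.

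Let $J(x,h)$ be the union of the intervals $I(\sigma)$ over the prefixes $\sigma$ that have $h$ vertices and end in $x$.
Distinct prefixes with $h$ vertices have disjoint intervals, and $a_j$ lies in the interval of every prefix of $Q_j$.
This proves (i).

A prefix that ends in $x$ is a clique, so its other vertices are parents of $x$.
Hence there are at most $2^{b-1}$ such prefixes.
For each of them we record which parents it uses, and the extra bits from the at most $b$ applications of Lemma~\ref{lem:intervals} that lead to its interval.
This proves (ii).
\end{proof}

To make the induction work we prove a statement that is stronger than Theorem~\ref{thm:upper}.
A \emph{boundaried graph} is a graph of tree-width at most $k$ with a list $s_1,\ldots,s_d$ of at most $b$ distinct vertices, its \emph{terminals}.
The other vertices are \emph{inner}.

A \emph{tape} over a finite set $A$ is a directed graph on $\Z\times A$ that is invariant under the shift $(z,\alpha)\mapsto(z+1,\alpha)$.
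The set $\{z\}\times A$ is its $z$-th \emph{cell}.
A \emph{pattern} consists of a \emph{length} $\ell\geq1$ and subsets $F_1,\ldots,F_b$ of the \emph{window} $[0,\ell)\times A$.
A boundaried graph \emph{fits} the pattern if there is an injection $\varphi$ from its inner vertices to the window such that
\begin{enumerate}[label=\textup{(F\arabic*)}]
 \item all out-neighbors of each $\varphi(v)$ lie in the window,
 \item distinct inner vertices $v,v'$ are adjacent if and only if there is an arc between $\varphi(v)$ and $\varphi(v')$ in at least one direction,
 \item an inner vertex $v$ is adjacent to the terminal $s_h$ if and only if $\varphi(v)\in F_h$.
\end{enumerate}
A tape is an \emph{$(m,p,\epsilon,C)$-tape} if it has a set of at most $p$ patterns with the following property:
every boundaried graph with $n\leq m$ inner vertices fits one of them whose length $\ell$ satisfies
\[
 \ell|A|\leq C(n+\epsilon m).
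\]

Let $c$ be a sufficiently large absolute integer, and define
\[
 q_0=2^{cb},\qquad q_{i+1}=2^{q_i^2},\qquad m_i=2^{q_i^5},\qquad\epsilon_i=2^{-i}.
\]
Then $q_i\geq4^b$, $q_i\geq1/\epsilon_i$, and $m_{i+1}\geq m_i^2$.
We may also assume that $q_i$ exceeds any given absolute constant.

\begin{lemma}\label{lem:step}
Let $i\geq0$, $C\geq1$, and $m_i^2\leq M\leq m_{i+1}^2$.
If there is an $(m_i,\,q_i/4^b,\,\epsilon_i,\,C)$-tape, then there is an $(M,\,q_{i+1}/4^b,\,\epsilon_{i+1},\,e^{6\epsilon_i}C)$-tape.
\end{lemma}
\begin{proof}
Write $q,m,\epsilon$ for $q_i,m_i,\epsilon_i$.
We call the given tape, with its cells and patterns, \emph{old}, and let $A$ be its underlying set.
We first construct the new tape and its patterns, without reference to any graph.

Since some graph fits an old pattern, we have $|A|\leq2Cm$.
Hence $\epsilon CM/(8q|A|)\geq m/(16q^2)\geq1$, and there is a positive integer $\lambda$ with
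\begin{equation}\label{eq:lambda}
 \frac{\epsilon CM}{16q}\leq\lambda|A|\leq\frac{\epsilon CM}{8q}.
\end{equation}
A new cell will consist of $\lambda$ consecutive old cells and a copy of a set $\Lambda$ of \emph{hub labels}.
So the new tape is over $A'=([0,\lambda)\times A)\cup\Lambda$.
All old arcs are kept, and every further arc will start at a hub label.

A \emph{type} is a triple $t=(P,T,r)$, where $P$ is an old pattern, $T\subseteq[b]$, and $0\leq r\leq b-|T|$.
We write $\ell_t$ for the length of $P$.
There are at most $(q/4^b)2^b(b+1)\leq q$ types, and we fix an order on them.
A \emph{plan} gives each type $t$ an integer $n_t\geq0$, such that
\[
 \ell':=1+\sum_tn_t\leq q^3.
\]
There are at most $q^{3q}\leq q_{i+1}/4^b$ plans.

A plan divides the new cells $1,\ldots,\ell'-1$ among the types, in order, giving $n_t$ consecutive cells to the type $t$.
We cut the $\lambda n_t$ old cells of $t$ into $\lfloor\lambda n_t/\ell_t\rfloor$ \emph{slots} of $\ell_t$ consecutive old cells each, numbered from $0$.
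For $t=(P,T,r)$, let $F(t,a,h)$ be the set $F_h$ of the pattern $P$, shifted into slot $a$ of $t$.

Next we define the hub labels.
Let $N=\lceil8bM/m\rceil$, let $W$ be as in Lemma~\ref{lem:names}, and let $R=NW$.
A hub label consists of
\begin{itemize}
 \item a short label for the parameter $N$,
 \item $b$ \emph{terminal bits},
 \item a plan, and
 \item for each type $t=(P,T,r)$, a string of extra bits as in Lemma~\ref{lem:cliques}(ii).
\end{itemize}
Together with the names in the short label, the string for $t$ determines sets $J_t(1),\ldots,J_t(r)$.

Since $N\leq M\leq m_{i+1}^2$, both $\log W$ and $\log(b\epsilon^{-1}\log R)$ are $O(q^2)$.
Also $b2^b\leq q$.
So a hub label consists of a number in $[N]$ and $O(q^4)$ further bits, which is at most $q^5/2$ bits.
Using \eqref{eq:lambda} and $C\geq1$, we get
\begin{equation}\label{eq:hubs}
 |\Lambda|\leq N\sqrt m\leq\frac{9bM}{\sqrt m}\leq\frac{\epsilon^2M}{16q}\leq\epsilon\lambda|A|.
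\end{equation}

A hub label in cell $0$ has two kinds of out-neighbors.
The first are the hub labels in cell $0$ to whose short labels its own short label points.
The second are the vertices of
\[
 F(t,a,|T|+h),
\]
for all types $t=(P,T,r)$, all $h\in[r]$, and all slots $a$ of $t$ with $a\in J_t(h)$.
Here the slots are those of the plan stored in the label.
A label that cannot be decoded has no out-neighbors.
The arcs for the other cells are obtained by shifting.

Finally, each plan gives one new pattern, of length $\ell'$.
For $g\in[b]$, its set $F'_g$ contains the hub labels in cell $0$ whose $g$-th terminal bit is $1$.
It also contains $F(t,a,h)$ for all types $t=(P,T,r)$ in which $g$ is the $h$-th smallest element of $T$, and all slots $a$ of $t$.
The number of new patterns is at most $q_{i+1}/4^b$, as required.

Now let $G$ be a boundaried graph with terminals $s_1,\ldots,s_d$ and $n\leq M$ inner vertices.
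Apply Lemma~\ref{lem:pieces} with $S=\{s_1,\ldots,s_d\}$ to obtain $X$, $V_1,\ldots,V_K$, and $H$.
As $M/m\geq m\geq b+1$, we have $|X|\leq N$ and $K\leq N\leq R/2$.
Name the hubs by Lemma~\ref{lem:names}.

For a piece $V_j$, let $T_j=\{g:s_g\in N(V_j)\}$ and $Q_j=N(V_j)\cap X$.
We view $G[V_j\cup N(V_j)]$ as a boundaried graph with inner vertices $V_j$.
Its list of terminals consists of the $s_g$ with $g\in T_j$, by increasing $g$, followed by $Q_j$ in the order of $H$.
This graph fits an old pattern $P_j$ whose length times $|A|$ is at most $C(|V_j|+\epsilon m)$.
The \emph{type of $V_j$} is $(P_j,T_j,|Q_j|)$.
Let $K_t$ be the number of pieces of type $t$, and put
\[
 n_t=\lceil(1+\epsilon)K_t\ell_t/\lambda\rceil.
\]

\begin{claim}
The numbers $n_t$ form a plan, and $\ell'|A'|\leq e^{6\epsilon}C(n+\epsilon M/2)$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:pieces}(i) and $M\geq m^2$, we have $\epsilon mK\leq4\epsilon n+\epsilon M/8$.
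Together with \eqref{eq:lambda} this gives
\begin{align*}
 \ell'\lambda|A|&\leq(1+\epsilon)\sum_tK_t\ell_t|A|+(q+1)\lambda|A|\\
 &\leq(1+\epsilon)C(n+\epsilon mK)+\epsilon CM/4\\
 &\leq(1+\epsilon)(1+4\epsilon)C(n+\epsilon M/2).
\end{align*}
The last expression is at most $15CM$.
So \eqref{eq:lambda} yields $\ell'\leq240q/\epsilon\leq q^3$, and we have a plan.
By \eqref{eq:hubs} we have $|A'|\leq(1+\epsilon)\lambda|A|$, and the inequality follows from $(1+\epsilon)^2(1+4\epsilon)\leq e^{6\epsilon}$.
\end{proof}

It remains to show that $G$ fits the pattern of this plan.
For each type $t$, apply Lemma~\ref{lem:cliques} to the cliques $Q_j$ of the pieces of type $t$.
We obtain addresses $a_j$ and sets $J_t(x,h)$.
The type $t$ has at least $\lfloor(1+\epsilon)K_t\rfloor$ slots, so these addresses are numbers of distinct slots.

On a piece $V_j$, let $\varphi$ be its embedding for $P_j$, shifted into slot $a_j$ of its type.
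A hub $x$ is mapped into cell $0$.
Its hub label consists of its short label with respect to $G[X]$ and $H$, its adjacencies to $s_1,\ldots,s_d$, the plan, and the extra bits for the sets $J_t(x,h)$.
Then $\varphi$ is injective.

The out-neighbors of a vertex of a piece lie in its own slot, and those of a hub lie in the cells $0,\ldots,\ell'-1$.
So (F1) holds.

For two hubs, (F2) holds by the property of short labels.
For two vertices of one piece it is inherited from the old tape.
Vertices of different pieces are not adjacent in $G$, and there is no arc between their images, as arcs do not leave their slots.
Now consider a hub $x$ and a vertex $v$ of a piece $V_j$ of type $t=(P,T,r)$.
There is no arc from $\varphi(v)$ to $\varphi(x)$.
There is an arc from $\varphi(x)$ to $\varphi(v)$ if and only if, for some $h\in[r]$,
\[
 a_j\in J_t(x,h)\quad\text{and}\quad\varphi(v)\in F(t,a_j,|T|+h).
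\]
The first condition says that $x$ is the $h$-th vertex of $Q_j$.
By (F3) for the old pattern, the second says that $v$ is adjacent to the $h$-th vertex of $Q_j$.
So the arc exists exactly when $xv$ is an edge, and (F2) holds.

For hubs, (F3) is ensured by the terminal bits.
For $v\in V_j$ as above, $\varphi(v)\in F'_g$ holds if and only if $g$ is the $h$-th smallest element of $T$ and $\varphi(v)\in F(t,a_j,h)$, for some $h$.
By (F3) for the old pattern, this happens exactly when $v$ is adjacent to $s_g$.
Thus $G$ fits the pattern, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Every graph of tree-width at most $k$ is a spanning subgraph of a $(b-1)$-tree, so its vertices have short labels.
For $N\leq m_0^2$ we have $W=2^{O(b)}$, and there are at most $2^{O(b^2)}N$ possible short labels.
Joining two of them when one points to the other proves the theorem for $n\leq m_0^2$.

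Short labels also start the induction.
Let $A$ consist of the short labels for $N=m_0$, each combined with $b$ terminal bits.
Within each cell, add an arc from one element to another if the short label of the first points to that of the second.
Use a single pattern of length $1$, in which $F_h$ consists of the elements whose $h$-th terminal bit is $1$.
This is an $(m_0,1,\epsilon_0,C_0)$-tape with $1\leq C_0\leq2^{O(b^2)}$.

Let $n>m_0^2$, and choose $i$ with $m_i^2\leq n\leq m_{i+1}^2$.
Apply Lemma~\ref{lem:step} with $M=m_1,\ldots,m_i$ in turn, and then once more with $M=n$.
Since $\sum_j6\epsilon_j=12$, we obtain a tape, over some set $A^*$, in which every $n$-vertex graph of tree-width at most $k$ fits a pattern with
\[
 \ell|A^*|\leq2e^{12}C_0n.
\]
Take the first $\lfloor2e^{12}C_0n/|A^*|\rfloor$ cells, starting from cell $0$, forget the directions of the arcs, and delete loops.
By (F2) the resulting graph is induced-universal, and it has at most $2^{O(k^2)}n$ vertices.
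\end{proof}

\section{Lower bound -- Proof of Theorem~\ref{thm:lower}}\label{sec:lower}
Let $L=\lfloor\sqrt{k/2}\rfloor\geq2$ and $B=4L^4$.
We define a random graph $G$ from the complete $B$-ary tree of depth $L$.
Each non-leaf node $y$ has its own set $X_y$ of $L^2$ vertices, divided into $L$ groups of size $L$.
For each child $c$ of $y$, choose a set $S_c\subseteq X_y$ with one vertex from each group, uniformly and independently of all other choices.
Finally, for each leaf we add one vertex, adjacent to all sets $S_c$ with $c$ on the path from the root to that leaf.

Let the bag of a node consist of the sets $S_c$ on the path to it, together with its own set $X_y$ or its leaf vertex.
This is a tree-decomposition with bags of size at most $2L^2$, so $G$ has tree-width at most $k$.
The number $n$ of vertices does not depend on the random choices, and $n\leq2B^L$.

\begin{lemma}\label{lem:entropy}
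If $U$ contains every outcome of $G$ as an induced subgraph, then $\log|V(U)|\geq\frac12L^2\log L$.
\end{lemma}
\begin{proof}
Put $\ell=\log|V(U)|$.
We may assume that $\ell\leq L^2\log L$.
Fix an embedding into $U$ for each outcome.
Choose a root-to-leaf path $c_0,c_1,\ldots,c_L$ uniformly and independently of $G$.
Let $Y$ be the image of the vertex of the leaf $c_L$.
For $j\in[L]$, let $\Lambda_j$ be the list of images of the vertices of $X_{c_{j-1}}$, and let $\Sigma_j\in[L]^L$ describe the choice of $S_{c_j}$.
Write
\[
 Z_j=(\Lambda_1,\ldots,\Lambda_j,\Sigma_1,\ldots,\Sigma_{j-1}),
\]
and let $\Ent$ denote Shannon entropy.

Since the embedding is induced, $\Sigma_j$ is a function of $Y$ and $\Lambda_j$.
Hence
\[
 \Ent(Y\mid Z_j)=\Ent(\Sigma_j\mid Z_j)+\Ent(Y\mid Z_j,\Sigma_j).
\]
For $j<L$ the last term is at least $\Ent(Y\mid Z_{j+1})$.
It follows that
\begin{equation}\label{eq:chain}
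 \ell\geq\Ent(Y\mid Z_1)\geq\sum_{j=1}^L\Ent(\Sigma_j\mid Z_j).
\end{equation}

Fix $j$, and condition on $c_{j-1}=y$.
Then $Z_j$ is a function of $G$ alone, and
\[
 \Ent(Z_j)\leq L^3\ell+L^2\log L\leq2L^5\log L.
\]
The sets $S_c$ for the $B$ children $c$ of $y$ are independent, each with entropy $L\log L$.
The node $c_j$ is a uniformly random child of $y$ and is independent of $G$.
By subadditivity,
\[
 \Ent(\Sigma_j\mid Z_j,c_j)=\frac1B\sum_c\Ent(S_c\mid Z_j)\geq L\log L-\frac{\Ent(Z_j)}{B}\geq\frac12L\log L.
\]
This holds for every $y$, and conditioning does not increase entropy.
So each term of the sum in \eqref{eq:chain} is at least $\frac12L\log L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We have $\log n=O(L\log L)=O(\sqrt k\log k)$, while $\frac12L^2\log L=(\frac18-o(1))k\log k$.
Now apply Lemma~\ref{lem:entropy}.
\end{proof}

\section{Open Problems}\label{sec:open}
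We have determined the order of $u(n,k)$ for each fixed $k$, but not its dependence on $k$.
The logarithm of $\sup_nu(n,k)/n$ lies between $\Omega(k\log k)$ and $O(k^2)$.
Our lower bound uses graphs that are small compared with $2^k$, and it does not rule out labels of $\log n+O(k)$ bits once $n$ is large enough in terms of $k$.

The functions of Lemma~\ref{lem:choices} come from a probabilistic argument, and we make no claim about the time needed to compute or compare labels.
For forests, adjacency can be tested in constant time~\cite{ADK}.
It would be good to have the same for bounded tree-width.

The most interesting question is whether planar graphs have induced-universal graphs with $O(n)$ vertices.
Our proof needs pieces with a bounded number of neighbors, so it does not apply to them.

\end{document}
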